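\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ini}{\mathrm{in}}

\begin{document}

\title{The Galois group of the Wronski map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Galois group of the Wronski map on every Schubert cell. It is the full symmetric group unless the partition is a hook or is self-conjugate, and we identify it in those cases too. This solves the monodromy problem of Eisenbud and Harris for linear series with Brill--Noether number zero. The same method gives the Galois group of the Calogero--Moser covering for $S_n$. We also prove that a doubly transitive Galois group of a Schubert problem on a Grassmannian is the full symmetric group, which settles a conjecture of Leykin and Sottile.
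\end{abstract}
\maketitle

\section{Introduction}

The Wronski map sends a space of polynomials to its Wronskian. On the Schubert cell $\Omega_\lambda$ of a partition $\lambda\vdash n$ it is a finite map $\pi_\lambda$, whose degree $N_\lambda$ is the number of standard tableaux of shape $\lambda$. Its fibres describe linear series on cuspidal curves \cite{EH83}, eigenvectors of the Gaudin model \cite{MTV13}, and endomorphisms of Verma modules for rational Cherednik algebras \cite{Bel}. Our main result determines its Galois group $G_\lambda$, that is, the group of permutations of a general fibre induced by monodromy.

\begin{thm}[Theorem~\ref{main}]
Let $\lambda\vdash n$ have at least two rows and two columns.
\begin{enumerate}
\item If $\lambda=(n-b,1^b)$, then $G_\lambda$ is $S_{n-1}$ acting on subsets of size $b$.
\item If $\lambda=\lambda^T$ is neither a hook nor $(2,2)$, then $G_\lambda$ is the Weyl group $W(D_{N_\lambda/2})$, acting by signed permutations.
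\item In all other cases $G_\lambda$ is the symmetric group $S_{N_\lambda}$.
\end{enumerate}
\end{thm}

The closest earlier result that we know is due to Liao and Rybnikov \cite{LR}. They show that if $\lambda$ is neither a hook nor self-conjugate, then the monodromy over the real numbers, which is an action of the cactus group, contains the alternating group. They also show that it equals the alternating group for infinitely many $\lambda$. Real monodromy therefore cannot decide the question.

Our starting point is Hird's description \cite{Hird} of the centre of the restricted rational Cherednik algebra. Using the coordinates of \cite{MTV09}, he reads the fibre $\pi_\lambda^{-1}(u^n)$ off the Young diagram. There is one generator for each cell, graded by hook length, and the relations are multilinear in the rows with non-zero Vandermonde coefficients. In Section 3 we extend this presentation across the boundary of $\Omega_\lambda$. In Section 4 the non-vanishing of the coefficients is used to prove that the Jacobian of $\pi_\lambda$ is irreducible. In Section 5 we show that the branch divisor almost determines $\lambda$, and deduce the local monodromy by induction.

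Rectangular partitions lead to a classical problem. When $g=(r+1)(g-d+r)$, a general curve of genus $g$ has finitely many linear series $g^r_d$. Eisenbud and Harris \cite{EH87} proved that monodromy permutes them transitively, and that the group is the full symmetric group if $r=1$. By work of Bercov and Proctor \cite{BP} and of Edidin \cite{Ed}, it contains the alternating group if $d\neq g-1$. We determine it in every case.

\begin{thm}[Theorem~\ref{curves}]
The monodromy group of the $N$ linear series $g^r_d$ on a general curve of genus $g=(r+1)(g-d+r)$ is $W(D_{N/2})$ if $d=g-1$ and $r\geq2$, and is $S_N$ otherwise.
\end{thm}

Bonnaf\'e and Rouquier \cite{BR} define Calogero--Moser cells using the Galois group of the centre of the rational Cherednik algebra over $\C[\mathfrak h]^W\otimes\C[\mathfrak h^*]^W$. They compute this group for cyclic groups and for type $B_2$. Our induction computes it for the symmetric groups.

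\begin{thm}[Theorem~\ref{cm}]
The Galois group of the Calogero--Moser covering for $W=S_n$ is $S_{n!}$.
\end{thm}

The same gap between alternating and symmetric groups appears for Schubert problems with general flags. Many of their Galois groups are known to contain the alternating group \cite{Vak,BMS} or to be doubly transitive \cite{SW}. Leykin and Sottile \cite{LS} conjectured that the group is the full symmetric group for every \emph{simple} problem, meaning one in which all but at most two conditions have codimension one. In Section 6 we close this gap by a separate argument, which does not use the Wronskian.

\begin{thm}[Theorem~\ref{schubert} and Corollary~\ref{simple}]
If the Galois group of a Schubert problem on a Grassmannian is doubly transitive, then it is the full symmetric group. This applies to all simple problems, all problems with only special conditions, and all problems on $\Gr(2,m)$ and $\Gr(3,m)$.
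\end{thm}

The first three theorems are proved in Section 7, which ends with examples. We work over $\C$ throughout.

\section{Partitions and their predecessors}

This section contains the two combinatorial lemmas needed for the induction. We identify a partition with its Young diagram. A \emph{predecessor} of $\lambda$ is a partition obtained by removing one corner. A partition is \emph{linear} if it is a single row or column, and is a \emph{hook} if it does not contain the cell $(2,2)$.

For non-linear partitions of $n$, write $\lambda\sim\kappa$ if both are hooks or if $\kappa\in\{\lambda,\lambda^T\}$. Let $C(\lambda)$ be the set of equivalence classes of non-linear predecessors of $\lambda$.

\begin{lem}\label{pred}
Suppose that $\lambda\vdash n\geq5$ is not a hook. Then it has a predecessor $\nu$ which is not a hook. If $n\geq6$ and $\lambda\neq\lambda^T$, we can choose $\nu$ so that in addition $\nu^T\not\subset\lambda$.
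\end{lem}
\begin{proof}
For the first claim remove any corner other than $(2,2)$. Now let $\lambda\ne\lambda^T$. A predecessor with $\nu^T\subset\lambda$ must equal $\lambda\cap\lambda^T$, so it is unique and self-conjugate. We are done if two predecessors are not hooks. Otherwise $\lambda$ is a non-square rectangle, or $(n-2,2)$, or its transpose. For $n\geq6$ the predecessor which is not a hook then has first row and first column of different lengths.
\end{proof}

\begin{lem}\label{reconstruct}
Let $\lambda,\kappa\vdash n\geq5$ be non-linear with $C(\lambda)=C(\kappa)$. Then either $\lambda\sim\kappa$, or their classes are those of $(4,2)$ and $(3,2,1)$.
\end{lem}
\begin{proof}
Suppose $\lambda\not\sim\kappa$. By Lemma~\ref{pred} neither is a hook.

Assume first that they have hooks among their predecessors. Then each is a hook with the cell $(2,2)$ added. Its class is determined by the smaller of the lengths of the first row and column, say $s$, where $2\leq s\leq n/2$. Its other predecessors have the same form, with parameter $s-1$ if $s\geq3$, and with parameter $s$ if $2s<n$. Two values of $s$ give the same set of parameters only when $n=6$. This is the stated exception.

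Now assume that no predecessor is a hook. Every predecessor of $\lambda$ lies in $\kappa$ or $\kappa^T$, so it equals $\lambda\cap\kappa$ or $\lambda\cap\kappa^T$. Thus $\lambda$ has at most two corners, and so does $\kappa$.

If $\lambda=(b^a)$ is a rectangle, then after transposing one or both partitions we have $\kappa=(b+1,b^{a-2},b-1)$. For $a\geq3$ this has three corners. For $a=2$ its predecessor $(b+1,b-2)$ lies in neither $\lambda$ nor $\lambda^T$. Hence both partitions have exactly two corners, which we name by
\[
\lambda\setminus\kappa=\{x\},\quad \lambda\setminus\kappa^T=\{x'\},\quad
\kappa\setminus\lambda=\{y\},\quad \kappa\setminus\lambda^T=\{y'\}.
\]
After exchanging the partitions and transposing $\kappa$ if necessary, $x'=(a,b)$ has the largest coordinate sum of the four. As $x'\in\kappa$, it is a corner of $\kappa$, and so $x'=y'$. Each partition is therefore $(b^a)$ with a second rectangle attached to the right or below.

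If the two rectangles are attached on different sides, they are the single cells $(1,b+1)$ and $(a+1,1)$. Then $x\in\kappa^T$ and $y\in\lambda^T$ force $a=b$, and so $\kappa=\lambda^T$. If they are attached on the same side, they are the two dominoes. By symmetry we may take $\lambda=(b+2,b^{a-1})$ and $\kappa=(b+1,b+1,b^{a-2})$. From $x\in\kappa^T$ we get $a\geq b+2$. Since $\kappa^T$ has only $b+1$ rows, it misses the whole last row of $\lambda$. So $b=1$ and $\lambda$ is a hook. Both conclusions are contradictions.
\end{proof}

\section{The Wronskian and the boundary of a Schubert cell}

Here we recall the presentation of the Wronski map and extend it to the boundary of the cell. Choose $k$ at least the length of $\lambda\vdash n$, and put $d_i=\lambda_i+k-i$. The cell $\Omega_\lambda\cong\C^n$ consists of the spaces $V\subset\C[u]$ with a basis
\begin{equation}\label{basis}
f_i=u^{d_i}+\sum_{j} f_{i,j}u^{d_i-j},\qquad 1\leq i\leq k,
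\end{equation}
where $d_i-j$ runs over the exponents below $d_i$ which are not among $d_1,\dots,d_k$. Equivalently, $j$ runs over the hook lengths in row $i$ \cite[Section 2]{Hird}. The Wronskian is expanded by multilinearity, using
\begin{equation}\label{vandermonde}
\Wr(u^{e_1},\dots,u^{e_k})=\Delta(e)\,u^{\sum e_i-\binom k2},\qquad \Delta(e)=\prod_{i<j}(e_j-e_i).
\end{equation}

Let $P_n$ be the space of monic polynomials of degree $n$, and let $\pi_\lambda:\Omega_\lambda\to P_n$ send $V$ to its monic Wronskian. Differentiating $V$ shows that this map does not depend on $k$. It is graded when $f_{i,j}$ and the coefficient of $u^{n-j}$ have degree $j$. It is finite of degree $N_\lambda=n!/\prod h$, the product being over the hook lengths $h$ of $\lambda$ \cite[Section 6]{Hird}.

For $m>d_1$ the cell lies in the Grassmannian of $k$-planes in $\C[u]_{<m}$. There the Wronskian is a linear projection without base points, so $\pi_\lambda$ extends to a finite map
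\[
\overline\pi_\lambda:\ \overline\Omega_\lambda=\bigsqcup_{\mu\subset\lambda}\Omega_\mu\longrightarrow\PP^n=\bigsqcup_{j\leq n}P_j,
\]
which is $\pi_\mu$ on $\Omega_\mu$. Let $J_\lambda$ be the Jacobian determinant of $\pi_\lambda$. It is homogeneous of degree $\binom{n+1}2-\sum h$, and is a non-zero constant if $\lambda$ is linear. Write $R_\lambda$ for its divisor and $B_\lambda=\pi_\lambda(R_\lambda)$ for the branch locus. Jacobians are always taken up to a non-zero scalar.

We use the following standard facts about a finite surjective map of smooth irreducible varieties with simply connected target. The monodromy group is transitive, and is generated by the conjugates of the local monodromies at general points of the branch divisor. The cycle lengths of a local monodromy are the ramification indices. The Jacobian vanishes to order $e-1$ along a divisor of ramification index $e$.

The next two lemmas account for the exceptions in the main theorem. Both symmetries are known, see \cite{HSZ} and \cite{HHS}.

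\begin{lem}\label{dual}
There is an isomorphism $\sigma:\overline\Omega_\lambda\to\overline\Omega_{\lambda^T}$ over $\PP^n$ which takes each $\Omega_\mu$ to $\Omega_{\mu^T}$. If $\lambda=\lambda^T$, it is an involution, and the codimension of its fixed locus in $\Omega_\lambda$ is the number of cells above the diagonal.
\end{lem}
\begin{proof}
The expression $\langle f,g\rangle=\sum_i(-1)^if^{(i)}g^{(m-1-i)}$ is independent of $u$ and is a non-degenerate form on $\C[u]_{<m}$. Put $\sigma(V)=V^\perp$. The flag given by degree, and the flag given by order of vanishing at any point, are self-orthogonal. So $\sigma$ transposes partitions and preserves the roots of the Wronskian. These roots are simple for general $V$ in the Grassmannian, so $\sigma$ preserves the Wronskian up to a scalar.

If $\lambda=\lambda^T$, take $m=2k$, so that the form is alternating. The coordinate of the cell $(i,j)$ is the coefficient of $u^{m-1-d_j}$ in $f_i$. Since $\langle u^a,u^b\rangle\neq0$ exactly when $a+b=m-1$, the equation $\langle f_i,f_j\rangle=0$ for $i<j$ is a non-trivial linear relation between the coordinates of $(i,j)$ and $(j,i)$. It is empty if these cells are not in $\lambda$.
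\end{proof}

\begin{lem}\label{hook}
Let $\lambda=(a+1,1^b)$ with $a,b\geq1$. Then $J_\lambda$ is irreducible, $B_\lambda$ is the set of $w$ such that $w'$ has a repeated root, and $G_\lambda$ is $S_{n-1}$ acting on subsets of size $b$.
\end{lem}
\begin{proof}
Take $k=b+1$ and $U=\C[u]_{\leq b}$. For $V\in\Omega_\lambda$ we have $V\cap U\in\Omega_{(1^b)}$ and $V+U\in\Omega_{(a)}$. Let $w,g_1,g_2$ be the monic Wronskians of $V$, $V\cap U$ and $V+U$. Apply Jacobi's identity
\[
\Wr(\Wr(E,f),\Wr(E,g))=\Wr(E)\,\Wr(E,f,g)
\]
with $E=(f_2,\dots,f_k)$, $f=1$ and $g=f_1$. It gives $w'=ng_1g_2$. The constant term of $f_1$ enters $w$ only through $w(0)$, linearly and with non-zero coefficient. So $(g_1,g_2,w(0))$ are coordinates on $\Omega_\lambda$, in which $\pi_\lambda$ is the multiplication map $P_b\times P_a\to P_{n-1}$ times the identity of $\C$. The Jacobian of multiplication is the resultant, which is irreducible. The other claims are now clear.
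\end{proof}

We turn to the boundary. Let $\rho\subset\lambda$ be a partition of $r$ such that no two cells of $\lambda/\rho$ share a column. Put $e_i=\rho_i+k-i$, so that $e_i\leq d_i<e_{i-1}$. If $g_1,\dots,g_k$ is the basis \eqref{basis} of a point $y\in\Omega_\rho$, consider the span of
\begin{equation}\label{chart}
g_i+\sum_{j=1}^{d_i-e_i}x_{i,j}u^{e_i+j},\qquad 1\leq i\leq k.
\end{equation}
These spaces form an $n$-dimensional linear subspace of a standard chart of the Grassmannian, and the general one lies in $\Omega_\lambda$. So $(y,x)$ are coordinates on an open subset $\C^n\subset\overline\Omega_\lambda$, which we call the \emph{chart of $\rho$}. The cell containing a point is read from the last non-zero $x_{i,j}$ in each row.

Write the Wronskian of \eqref{chart} as $\sum_{t=0}^n a_tu^t$. The ramification divisor of $\overline\pi_\lambda$ in the chart is defined by the determinant $\mathcal J$ of the square matrix with rows $(a_t,\partial a_t/\partial y,\partial a_t/\partial x)$. Give $x_{i,j}$ weight $j$ and the coordinates of $y$ weight $0$. Let $\ini(F)$ be the part of lowest weight of a polynomial $F$. With the convention $x_{i,0}=1$, define
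\[
q_s=\sum_{j_1+\dots+j_k=s}\Delta(e_1+j_1,\dots,e_k+j_k)\,x_{1,j_1}\cdots x_{k,j_k},\qquad 1\leq s\leq n-r.
\]
The exponents $e_i+j_i$ are distinct, so every coefficient is non-zero. Let $K$ be the Jacobian of $q_1,\dots,q_{n-r}$.

\begin{prop}\label{initial}
In each of the following cases $\ini(\mathcal J)=J_\rho(y)K(x)$. After renaming and rescaling the variables, $K$ is as stated.
\begin{enumerate}
\item If $\lambda/\rho$ lies in one row, then $K=1$.
\item If $\lambda/\rho$ has two cells in different rows, then $K=x_1-x_2$.
\item If $\lambda/\rho$ has three cells in two rows, then $K=x_2(x_1-x_2)-x_3$, where $x_3$ has weight two.
\item If $\lambda/\rho$ has three cells in three rows, then for some non-zero $\gamma_i$,
\[
K=\gamma_1x_2x_3(x_2-x_3)+\gamma_2x_3x_1(x_3-x_1)+\gamma_3x_1x_2(x_1-x_2).
\]
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{vandermonde}, $a_{r+s}$ is $q_s$ plus terms of higher weight. Replace $x_{i,j}$ by $\epsilon^jx_{i,j}$ and divide $a_{r+s}$ by $\epsilon^s$. As $\epsilon\to0$ the list of coefficients tends to $a_0(y,0),\dots,a_r(y,0),q_1,\dots,q_{n-r}$. The first $r+1$ entries are the coefficients of the Wronskian of $y$, so the determinant of this list is $J_\rho K$. Hence $\ini(\mathcal J)=J_\rho K$ whenever $K\neq0$.

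In case (1) the $q_s$ are multiples of the variables. In the other cases they are, up to scalars,
\begin{gather*}
(x_1+x_2,\ x_1x_2),\qquad (x_1+x_2,\ x_3+x_1x_2,\ x_2x_3),\\
(x_1+x_2+x_3,\ \gamma_1x_2x_3+\gamma_2x_3x_1+\gamma_3x_1x_2,\ x_1x_2x_3).
\end{gather*}
Their Jacobians are as stated.
\end{proof}

\section{The ramification divisor}

The aim of this section is to prove that $J_\lambda$ is irreducible. We do so by following the components of $R_\lambda$ into the boundary.

\begin{lem}\label{factor}
In cases (3) and (4) of Proposition~\ref{initial}, every non-constant factor $K'$ of $K$ vanishes at one of the points $(0,1,1)$, $(1,0,1)$, $(1,1,0)$. In case (3) it vanishes at $(1,1,0)$.
\end{lem}
\begin{proof}
In case (3), $K$ is irreducible. In case (4), suppose that $K'$ vanishes at none of the points. Then the form $K/K'$ vanishes at all three. They are linearly independent, so $K/K'$ is quadratic and $K'$ is linear. On $x_3=0$ the form $K'$ divides $x_1x_2(x_1-x_2)$, so it is a non-zero multiple of $x_1$ or of $x_2$. The same holds on the other two coordinate planes. Thus exactly one of any two coefficients of $K'$ is non-zero, which is impossible for three coefficients.
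\end{proof}

\begin{thm}\label{irreducible}
If $\lambda$ is not linear, then $J_\lambda$ is an irreducible polynomial.
\end{thm}
\begin{proof}
We use induction on $n$. By Lemma~\ref{hook} we may assume that $\lambda$ is not a hook. Removing one or two corners of $\lambda$ then leaves a non-linear partition. By a \emph{component} we mean the closure in $\overline\Omega_\lambda$ of an irreducible component of $R_\lambda$.

\emph{Step 1. For each predecessor $\nu$ exactly one component meets $\Omega_\nu$, and it has multiplicity one.} In the chart of $\nu$ we have $\mathcal J|_{x=0}=J_\nu$, which is irreducible. So exactly one irreducible factor of $\mathcal J$, counted with multiplicity, has a zero on $\Omega_\nu$. We also see that $\overline\pi_\lambda$ is unramified at a general point of $\Omega_\nu$. Hence in every chart the irreducible factors of $\mathcal J$ define components.

\emph{Step 2. This component does not depend on $\nu$.} Let $\nu\neq\nu'$ be predecessors and use the chart of $\rho=\nu\cap\nu'$. Taking initial forms is multiplicative and $J_\rho$ is irreducible. So some irreducible factor $F$ of $\mathcal J$ has initial form $J_\rho$ or $J_\rho\cdot(x_1-x_2)$. Then $F|_{x_2=0}$ is not a scalar times a power of $x_1$, so it has a zero with $x_1\neq0$. Likewise $F|_{x_1=0}$ has a zero with $x_2\neq0$. One of these zeros lies in $\Omega_\nu$ and the other in $\Omega_{\nu'}$.

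\emph{Step 3. Every component meets $\Omega_\nu$ for some predecessor $\nu$.} Suppose that the component $Z$ does not. The boundary of $\overline\Omega_\lambda$ is a hyperplane section, so it meets $Z$ in dimension $n-2$. Therefore $Z$ contains $\overline\Omega_\mu$ for some $\mu\vdash n-2$. By Proposition~\ref{initial}(1), $\lambda/\mu$ is not a horizontal domino, and by Lemma~\ref{dual} it is not a vertical one. So it consists of two corners of $\lambda$.

At most one cell of $\mu$ is adjacent to both of these corners. If that cell were the only corner of $\mu$, then $\lambda$ would be $(2,1)$. So we may remove a corner of $\mu$ which is not adjacent to both, obtaining $\rho$. After transposing if necessary, we are in case (3) or (4) of Proposition~\ref{initial}.

Let $F$ be the factor of $\mathcal J$ defining $Z$ in the chart of $\rho$. It vanishes on $\Omega_\rho$, so $\ini(F)$ has positive weight and is divisible by a non-constant factor of $K$. Take the point given by Lemma~\ref{factor}, and let $x_i$ be its zero coordinate. Since $x_i$ does not divide $K$, the polynomial $\ini(F)|_{x_i=0}$ is non-zero, and so it is the initial form of $F|_{x_i=0}$. It vanishes when the other two $x$ variables equal $1$. Hence $F|_{x_i=0}$ is not a monomial, and it has a zero at which those two variables are non-zero. This zero lies in the cell of a predecessor, a contradiction.

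The three steps show that $R_\lambda$ is reduced and irreducible.
\end{proof}

\begin{example}
For $\lambda=(3,2)$ take $f_1=u^4+au^3+eu+h$ and $f_2=u^2+bu+c$. Then
\[
\Wr(f_2,f_1)=2u^5+(a+3b)u^4+(2ab+4c)u^3+(3ac-e)u^2-2hu+(ce-bh),
\]
and $J_\lambda=2h+18c^2+(a-3b)(e+3ac)$. This is irreducible because it is linear in $h$.
\end{example}

\section{Recovering the partition from the branch divisor}

Let $\lambda$ be non-linear. By Theorem~\ref{irreducible}, $B_\lambda$ is an irreducible hypersurface. The local monodromy around it is a product of $\delta_\lambda$ disjoint transpositions, where $\delta_\lambda$ is the degree of $R_\lambda\to B_\lambda$. In this section we calculate $\delta_\lambda$. Write $\deg B_\lambda$ for the weighted degree of the equation of $B_\lambda$, and $\overline B_\lambda$ for its closure in $\PP^n$.

\begin{lem}\label{restrict}
We have $\delta_\lambda\deg B_\lambda=N_\lambda\deg J_\lambda$. Moreover, as divisors on $P_{n-1}$,
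\begin{equation}\label{branching}
\delta_\lambda\,\overline B_\lambda|_{P_{n-1}}=\sum_\nu\delta_\nu B_\nu,
\end{equation}
where $\nu$ runs over the non-linear predecessors of $\lambda$.
\end{lem}
\begin{proof}
The divisor $\delta_\lambda B_\lambda$ is defined by the norm of $J_\lambda$, which gives the first formula. Over the open set $P_n\cup P_{n-1}$ the map $\overline\pi_\lambda$ is a finite map of smooth varieties, hence flat. In the chart of a predecessor $\nu$ the coefficient $a_n$ is a non-zero multiple of $x$. So the scheme theoretic preimage of $P_{n-1}$ is the disjoint union of the cells $\Omega_\nu$. The ramification divisor restricts to $R_\nu$ on $\Omega_\nu$ by Proposition~\ref{initial}(1). Norms commute with base change, and \eqref{branching} follows.
\end{proof}

\begin{thm}\label{branch}
Let $\lambda,\kappa\vdash n$ be non-linear.
\begin{enumerate}
\item Suppose that $\lambda$ is not a hook. Then $\delta_\lambda=2$ if $\lambda=\lambda^T\neq(2,2)$, and $\delta_\lambda=1$ otherwise. In the first case $\sigma$ exchanges the two ramification points over a general point of $B_\lambda$.
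\item We have $B_\lambda=B_\kappa$ if and only if $\lambda\sim\kappa$.
\end{enumerate}
\end{thm}
\begin{proof}
Equivalent partitions have the same branch divisor by Lemmas~\ref{dual} and~\ref{hook}. We prove the remaining claims together by induction on $n$. There is nothing to prove for $n=3$. For $n=4$ we have $\delta_{(2,2)}=1$, since $N_{(2,2)}=2$. Thus $\deg B_{(2,2)}=4$, whereas the branch divisor of the hooks has degree $6$.

Let $n\geq5$, and suppose that $\lambda$ is not a hook. Choose $\nu$ as in Lemma~\ref{pred}. By \eqref{branching} and claim (2) for $n-1$, the number $\delta_\lambda$ is at most the sum of $\delta_{\nu'}$ over the predecessors $\nu'$ lying in the set $\{\nu,\nu^T\}$. By claim (1) for $n-1$ this sum is at most $2$. If $\lambda\neq\lambda^T$, then $\nu=(2,2)$ or $\nu^T\not\subset\lambda$, and the sum is $1$.

If $\lambda=\lambda^T$, then at least two cells lie above the diagonal. By Lemma~\ref{dual} the involution $\sigma$ preserves $R_\lambda$ but does not fix it pointwise. So $\delta_\lambda$ is even. This proves (1).

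Suppose that $B_\lambda=B_\kappa$. Comparing supports in \eqref{branching} gives $C(\lambda)=C(\kappa)$. By Lemma~\ref{reconstruct} it remains to separate $(4,2)$ from $(3,2,1)$. By (1) and Lemma~\ref{restrict},
\[
\deg B_{(4,2)}=9\cdot6=54,\qquad \deg B_{(3,2,1)}=16\cdot7/2=56.\qedhere
\]
\end{proof}

\section{Schubert problems with general flags}

A fibre of the Wronski map is a Schubert problem for osculating flags. In this section the flags and the conditions are arbitrary, and the Galois group is the monodromy group obtained by varying all the flags. We use the translation into quiver representations from \cite{DSW}. The idea of sorting pairs of solutions by their relative position is due to Sottile and White \cite{SW}. We apply it at a point where the solutions are ramified.

\begin{thm}\label{schubert}
The Galois group of a Schubert problem on a Grassmannian is generated by involutions. If it is doubly transitive, then it is the full symmetric group. In particular it is never the alternating group on three or more solutions.
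\end{thm}
\begin{proof}
Regard a list of flags in $\C^m$ as a representation of a star-shaped quiver on a graded vector space $M$. Let $\mathcal B$ be the affine space of all representations on $M$. For general flags every solution lies in the open Schubert cells. So the solutions are the subrepresentations of a fixed dimension vector. Let $\mathcal X$ be the variety of representations together with such a subrepresentation. It is a vector bundle over a product $\mathbb G$ of Grassmannians, and $p:\mathcal X\to\mathcal B$ is proper and generically finite, with the required monodromy group. As $\mathcal X$ is irreducible, the infinite fibres lie over a set of codimension at least two. Its complement is simply connected, so the group is generated by local monodromies.

Let $b$ be a general point of a component of the branch divisor. Let $V,V'$ be points over $b$, possibly equal, with ramification indices $e,e'\geq2$. The germ of $Z=\mathcal X\times_{\mathcal B}\mathcal X$ at $(V,V')$ is the product of the plane curve $s^e=s'^{e'}$ with a smooth germ. Its singular locus $\Sigma$ is smooth, has codimension one, and maps isomorphically to the branch divisor. As $b$ is general, $\dim(V\cap V')$ is constant along $\Sigma$.

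We now describe this germ in a second way. Choose a graded decomposition $M=I\oplus A\oplus A'\oplus C$ with $V=I\oplus A$ and $V'=I\oplus A'$. For a graded linear map $\phi:I\to C$ put $V'_\phi=\mathrm{graph}(\phi)\oplus A'$. The pairs $(V,V'_\phi)$ form a transverse slice to the orbit of the graded automorphisms of $M$ in $\mathbb G\times\mathbb G$, and $V\cap V'_\phi=\ker\phi$. Write $\xi_{YX}$ for the block from $X$ to $Y$ of a representation $\xi$ preserving $V$. Then $\xi$ preserves $V'_\phi$ exactly when
\[
\xi_{AA'}=0,\qquad \xi_{AI}=-\xi_{AC}\phi,\qquad \xi_{CA'}=\phi\,\xi_{IA'},\qquad
\xi_{CC}\,\phi=\phi\,(\xi_{II}+\xi_{IC}\phi).
\]
The first three equations eliminate variables. In the last we take $\xi_{II}+\xi_{IC}\phi$ as a new variable. So, up to smooth factors, $Z$ is defined by homogeneous linear equations in $\phi$, whose coefficients are functions on a smooth germ $T$.

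Eliminate as many entries of $\phi$ as possible. We are left with unknowns $\phi_1,\dots,\phi_h$ and coefficients which vanish at the base point. This embedding in $T\times\C^h$ is minimal. Since $Z$ is a reduced singular hypersurface, its ideal is principal, and by Nakayama's lemma it is generated by one of the equations, say $\sum_i g_i\phi_i$.

The constancy of $\dim(V\cap V')$ means that $\phi=0$ on $\Sigma$. The partial derivatives $g_i$ also vanish on $\Sigma$. Therefore
\[
\dim T+h-2=\dim\Sigma\leq\dim T-1,
\]
and $h=1$. The equation is $g_1\phi_1=0$, where $g_1$ is reduced and $\{g_1=0\}\subset T$ is isomorphic to $\Sigma$, hence smooth. So $Z$ has two smooth transverse branches, which forces $e=e'=2$. This proves that each local monodromy is an involution.

We have $\phi=0$ on one branch, and $\phi\neq0$ at a general point of the other. Both branches dominate $\mathcal B$. If $V\neq V'$, they give two pairs of distinct solutions of a general problem whose intersections have different dimensions. The group is then not doubly transitive. So in the doubly transitive case every local monodromy is a transposition. A transitive group generated by transpositions is the full symmetric group. Finally, $A_d$ is doubly transitive for $d\geq4$, and $A_3$ has no involutions.
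\end{proof}

\begin{cor}\label{simple}
The Galois group is the full symmetric group for every simple Schubert problem, every problem with only special conditions, and every problem on $\Gr(2,m)$ or $\Gr(3,m)$.
\end{cor}
\begin{proof}
Sottile and White \cite{SW} prove double transitivity for problems with only special conditions and for problems on $\Gr(2,m)$ and $\Gr(3,m)$. We check it for a simple problem on $\Gr(k,m)$ with at least two solutions.

Two of the conditions define an irreducible Richardson variety $X$, of dimension $n$ say. The others ask that $V\in X$ meet subspaces $W_1,\dots,W_n$ of codimension $k$. A general pair $V,V'\in X$ has $\dim(V\cap V')\leq k-2$. Otherwise $X$, being a linear section of the Grassmannian, would contain the line through any two of its points and so would have degree one.

For $V\neq V'$, the set $E$ of subspaces $W$ meeting both has pure codimension two. Those $W$ which contain independent vectors $v\in V$ and $v'\in V'$ form an irreducible set. The others meet $V\cap V'$, which for a general pair is a condition of codimension at least three. So $E$ is irreducible for a general pair.

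Now consider the variety of tuples $(V,V',W_1,\dots,W_n)$ in which $V\neq V'$ are solutions. Its fibres over $X\times X$ are the sets $E^n$. By dimension, a component which dominates the space of the $W_i$ also dominates $X\times X$. There is only one such component, which proves double transitivity.
\end{proof}

\section{The Galois groups}

We can now prove the main theorem and its applications.

\begin{thm}\label{main}
Let $\lambda\vdash n$ be non-linear. If $\lambda=(n-b,1^b)$, then $G_\lambda$ is $S_{n-1}$ acting on subsets of size $b$. If $\lambda=\lambda^T$ is neither a hook nor $(2,2)$, then $G_\lambda=W(D_{N_\lambda/2})$. Otherwise $G_\lambda=S_{N_\lambda}$.
\end{thm}
\begin{proof}
Hooks were treated in Lemma~\ref{hook}. In general $G_\lambda$ is transitive and is generated by the conjugates of the local monodromy around $B_\lambda$. In the last case these are transpositions by Theorem~\ref{branch}, so $G_\lambda=S_{N_\lambda}$.

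In the second case $\sigma$ acts freely on a general fibre and commutes with $G_\lambda$. Label the fibre by vectors $\pm\varepsilon_i$ so that $\sigma=-1$. By Theorem~\ref{branch} each generator has the form $(a\ b)(\sigma a\ \sigma b)$ with four distinct entries. It is thus the reflection in a root $\pm\varepsilon_i\pm\varepsilon_j$. By transitivity the pairs $\{i,j\}$ which occur form a connected graph. After changing signs along a spanning tree, $G_\lambda$ contains all permutations of the $\varepsilon_i$. Transitivity then requires the reflection in some $\varepsilon_i+\varepsilon_j$ as well. These generate $W(D_{N_\lambda/2})$.
\end{proof}

For general $z_1,\dots,z_n$, the joint eigenlines of the Gaudin Bethe algebra on the Specht module of $\lambda$ correspond to the points of $\Omega_\lambda$ with Wronskian $\prod(u-z_i)$, and the eigenvalues are coordinates of these points \cite{MTV13,KP}.

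\begin{cor}
The Galois group of these eigenlines over $\C(z_1,\dots,z_n)$ is $G_\lambda$.
\end{cor}
\begin{proof}
The divisor $B_\lambda$ is not the set of polynomials with a repeated root. This holds for $(2,1)$ by Lemma~\ref{hook}, and follows in general from \eqref{branching} by induction. So the loops around $B_\lambda$, which generate $G_\lambda$, lift to the space of ordered roots.
\end{proof}

For linear series put $k=r+1$ and $l=g-d+r$, and assume that $g=kl$. A general curve has exactly $N=N_{(l^k)}$ series $g^r_d$, and all are complete \cite{GH}. If $k=1$ or $l=1$ then $N=1$.

\begin{thm}\label{curves}
Let $k,l\geq2$. The monodromy group $G$ of the series $g^r_d$ on a general curve of genus $kl$ is $W(D_{N/2})$ if $k=l\geq3$, and is $S_N$ otherwise.
\end{thm}
\begin{proof}
Put $\lambda=(l^k)$. We first show that $G$ contains $G_\lambda$, using the cuspidal curves of \cite{EH83}. Let $\mathcal B$ parametrise tricanonically embedded integral curves of arithmetic genus $g$ with at worst nodes and ordinary cusps. It is smooth and irreducible. Let $\mathcal G\to\mathcal B$ be the relative variety of series $g^r_d$. By its determinantal construction, every component has dimension at least $\dim\mathcal B$.

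For squarefree $w\in P_g$, let $C_w$ be the rational curve with cusps at the roots of $w$. Over a dense open subset of $P_g$ this family is induced by a map to $\mathcal B$. A $g^r_d$ on $C_w$ pulls back to a space of polynomials whose Wronskian is divisible by $w^{k-1}$. The degree of that Wronskian is at most $k(d+1-k)=g(k-1)$, so it equals $w^{k-1}$. There are finitely many such spaces. None has a base point at a cusp, so each determines its line bundle on $C_w$. Thus $C_w$ has finitely many $g^r_d$.

Let $V\in\pi_\lambda^{-1}(w)$. Let $V^\vee$ be the $k$-dimensional space spanned by the Wronskians of $k-1$ elements of $V$. These have degree at most $(k-1)(l+1)=d$. At a root of $w$ the vanishing orders of $V$ are $0,\dots,k-2,k$, so those of $V^\vee$ are $0,2,\dots,k$. Hence $V^\vee$ is a $g^r_d$ on $C_w$. The classical identity $V^{\vee\vee}=w^{k-2}V$ shows that for general $w$ we obtain $N$ distinct series.

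Each of them is isolated in its fibre of $\mathcal G$, so has a neighbourhood which is finite and surjective over a neighbourhood of $C_w$ in $\mathcal B$. A general fibre has only $N$ points. So each of these maps has degree one and, as $\mathcal B$ is smooth, is a homeomorphism. The covering over the general curves therefore extends across the curves $C_w$, and $G\supset G_\lambda$. By Theorem~\ref{main} we are done unless $k=l\geq3$.

In that case $d=g-1$, and $G$ commutes with the involution $L\mapsto\omega\otimes L^{-1}$. The curves having a theta characteristic with at least three independent sections form a locus of codimension at least two \cite{Tei}. So the involution acts freely on a general fibre.

Consider the local monodromy around a divisor in Teichm\"uller space. The line bundles in one of its cycles have a common limit. If the involution preserved the cycle, that limit would be a theta characteristic with at least three sections. So the cycles are exchanged in pairs, and the local monodromy is even. Teichm\"uller space is simply connected, so the sign of the monodromy factors through the mapping class group. This group is perfect \cite{Pow}, and hence $G$ consists of even permutations. The even permutations commuting with a free involution form a copy of $W(D_{N/2})$. Therefore $G=G_\lambda$.
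\end{proof}

For $W=S_n$, $\mathfrak h=\C^n$ and $c\neq0$, the spectrum of the centre of the rational Cherednik algebra at $t=0$ is the space of pairs of $n\times n$ matrices with $[X,Y]+1$ of rank one, up to conjugation \cite{EG}. The Calogero--Moser covering sends $(X,Y)$ to the two characteristic polynomials. It has degree $n!$.

\begin{thm}\label{cm}
The Galois group of this covering is $S_{n!}$.
\end{thm}
\begin{proof}
Fix distinct eigenvalues $y_1,\dots,y_n$ of $Y$ such that the numbers $t_{ij}=(y_i-y_j)^{-2}$, for $i<j$, are distinct. The pairs with these eigenvalues form a space $\C^n$, where $X$ has diagonal entries $z_i$ and other entries $1/(y_i-y_j)$ \cite{Wil}. It suffices to show that $\pi:z\mapsto\det(u-X)$ has monodromy group $S_{n!}$.

The determinant is affine in each $z_i$, and $\pi$ extends to a finite map $(\PP^1)^n\to\PP^n$ of degree $n!$. On the stratum where $z_i$ is finite exactly for $i\in I$, it is the map $\pi_I$ of the principal submatrix indexed by $I$. Near this stratum use the coordinates $x_i=-1/z_i$ for $i\notin I$, each of weight one. In $\det(u-X)\prod_{i\notin I}x_i$, the coefficient of a product of $s$ of these coordinates is monic in $u$ of degree $|I|+s$. So Proposition~\ref{initial} holds with $q_s$ the elementary symmetric polynomials. For $n\geq4$ the three steps of Theorem~\ref{irreducible} apply, with subsets in place of partitions.

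We check the first two cases directly. For $n=2$ the polynomial is $(u-z_1)(u-z_2)+t_{12}$. The Jacobian is $z_1-z_2$, and the branch divisor consists of the quadratics of discriminant $-4t_{12}$. For $n=3$ the Jacobian is
\[
\pm(z_1-z_2)(z_2-z_3)(z_3-z_1)+t_{12}(z_1-z_2)+t_{23}(z_2-z_3)+t_{13}(z_3-z_1).
\]
If it were reducible, then after renumbering it would vanish on a plane $z_1-z_2=c$. The quadratic terms on this plane force $c=0$, and then $t_{23}=t_{13}$, a contradiction. So the Jacobian is irreducible for all $n\geq2$.

Formula \eqref{branching} holds with the same proof. Applying it repeatedly shows that the branch divisor of $\pi_I$ determines the set of $t_{ij}$ with $i,j\in I$, and hence determines $I$. So the divisors on the right of \eqref{branching} are distinct, and $\delta=1$ by induction. The group is therefore transitive and generated by transpositions.
\end{proof}

We finish with two examples.

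\begin{example}
Up to transposition, the non-linear partitions of $6$ give the following groups.
\[
\begin{array}{c|ccccc}
\lambda&(5,1)&(4,1,1)&(4,2)&(3,3)&(3,2,1)\\\hline
N_\lambda&5&10&9&5&16\\
G_\lambda&S_5&S_5&S_9&S_5&W(D_8)
\end{array}
\]
\end{example}

\begin{example}
A general curve of genus $12$ has $462$ series $g^2_{10}$, and their monodromy group is $S_{462}$. A general curve of genus $9$ has $42$ series $g^2_8$, which form $21$ residual pairs. Their monodromy group is $W(D_{21})$, of order $2^{20}\cdot21!$.
\end{example}

\end{document}
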